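# Decomposing tensor products of irreducible representations of GL(m|n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the indecomposable summands of tensor products of irreducible representations of the complex supergroup GL(m|n), including those of superdimension zero, and give a recursive rule for all their multiplicities. We also prove the conjecture of Heidersdorf and Weissauer on the Tannaka group of the semisimplified category. The tools are a refinement of the Duflo–Serganova functor, modelled on the Brauer construction, and the Hodge theory of the Casimir operator.

## 1. Introduction

Let $G=GL(m|n)$ with $m\ge n$. Let $\mathcal T=\mathcal T_{m|n}$ be the category of direct summands of finite sums of tensor products of simple $G$-modules. We determine its indecomposable objects and the decomposition of any tensor product of simple modules.

### Previous results

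Complete answers were known for mixed tensors, which include the projective modules [CW, H], and in small rank, notably for $GL(2|2)$ [HW4].

To attack the general problem, Heidersdorf and Weissauer computed the Duflo–Serganova functor $DS$ on simple $GL(n|n)$-modules [HW1]. They then showed that the semisimplification of $\mathcal T_{k|k}$ is, up to parity shifts, $\operatorname{Rep}H_k$ for a pro-reductive group $H_k$ [HW2]. They determined $H_k$ apart from possible "exceptional" factors, and conjectured that these do not occur. The case $m>n$ is treated in [HW3]. These results describe tensor products only modulo summands of superdimension zero. The general Green correspondence of [ESS] also concerns modules of nonzero superdimension.

### Notation

Modules are finite-dimensional, with parity given by the action of $\operatorname{diag}(1_m,-1_n)$. This only discards parity shifts. We write $V$ for the standard module, $L(\lambda)$ for the simple modules and $P(\lambda)$ for their projective covers. The multiplicity of $X$ as a direct summand of $M$ is $(M:X)$, and composition multiplicities are written $[M:L]$.

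For a dominant weight $\lambda$ put
$$I_\times(\lambda)=\{\lambda_i-i+1\}_{i\le m},\qquad I_\circ(\lambda)=\{j-m-\lambda_{m+j}\}_{j\le n}.$$
Label an integer by $\vee$ if it lies in both sets, by $\times$ or $\circ$ if it lies only in the corresponding set, and by $\wedge$ otherwise. The symbols $\times,\circ$ form the *core*, which determines the block. Join each $\vee$ to a $\wedge$ on its right by a *cup*, matching them as brackets. The number of cups is the *atypicality* of $\lambda$. A $\wedge$ on no cup is *free*.

Write $\nu\subset_k\lambda$ if $\nu$ is a weight of $GL(m-k|n-k)$ with the same core as $\lambda$, and every cup of $\nu$ is a cup of $\lambda$. The map
$$\varphi_\nu(p)=p+\#\{a\in I_\times(\nu):a>p\}-\#\{a\in I_\circ(\nu):a<p\}$$
is an increasing bijection from the free positions of $\nu$ to $\mathbb Z$. Let $\lambda/\nu$ be the weight of $GL(k|k)$ whose $\vee$'s are the images of the $k$ additional $\vee$'s of $\lambda$. For $k=1$ we regard $\lambda/\nu$ as an integer $a$, so that $L(\lambda/\nu)=\mathrm{Ber}^a$.

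For $0\le k\le n$, embed $K_k=GL(k|k)$ in $G$ as the middle block and $C_k=GL(m-k|n-k)$ as the complementary block. A morphism $f$ is *negligible* if $\operatorname{str}(fg)=0$ for all $g$ in the opposite direction. For an indecomposable $K_k$-module $Y$ with $\operatorname{sdim}Y\ne0$, define the $C_k$-module
$$\mathrm{Br}_Y M=\operatorname{Hom}_{K_k}(Y,M)/\{\text{negligible maps}\},$$
allowing both even and odd maps. The $k$-th *Brauer functor* is
$$\mathrm{Br}_kM=\bigoplus_Y Y\boxtimes \mathrm{Br}_YM ,$$
where the first factor is taken in the semisimplification of $\operatorname{Rep}K_k$. In particular $\mathrm{Br}_0M=M$.

Let $\mathcal Y_k$ be the set of indecomposables of nonzero superdimension in $\mathcal T_{k|k}$. It is identified with the set of irreducible representations of $H_k$, and $V_\mu$ denotes the one corresponding to $L(\mu)$. For a $K_{i+j}$-module $Y$ put $\operatorname{Res}_{i,j}Y=\mathrm{Br}_j\mathrm{Br}_iY$.

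### Results

**Theorem A (branching).** $\displaystyle \mathrm{Br}_kL(\lambda)\cong\bigoplus_{\nu\subset_k\lambda}L(\lambda/\nu)\boxtimes L(\nu).$

For $k=1$ this is the formula for $DS$ in [HW1].

**Theorem B (classification).** The indecomposable objects of $\mathcal T$ are in bijection with the triples $(k,Y,\nu)$, where $0\le k\le n$, $Y\in\mathcal Y_k$, and $\nu$ is a dominant weight of $GL(m-k|n-k)$. The corresponding module $X(k,Y,\nu)$ has the following properties.

1. It is the unique indecomposable $G$-module $X$ with $\mathrm{Br}_kX\cong Y\boxtimes P(\nu)$.
2. $(M:X(k,Y,\nu))=(\mathrm{Br}_YM:P(\nu))$ for every $G$-module $M$.
3. $\mathrm{Br}_iX(k,Y,\nu)=0$ for $i>k$. If $i\le k$ and $\operatorname{Res}_{i,k-i}Y=\bigoplus_a Y'_a\boxtimes Y''_a$, then
$$\mathrm{Br}_iX(k,Y,\nu)\cong\bigoplus_aY'_a\boxtimes X(k-i,Y''_a,\nu).$$

**Theorem C.** Conjecture 1.4 of [HW2] holds. In particular $H_k$ is connected, and its characters are the powers of the Berezinian. Its derived group is the product, over maximally atypical $\mu$ modulo duality and Berezinian twists, of the following groups: $SL(V_\mu)$ if $L(\mu)$ is not self-dual up to twist, and otherwise $SO(V_\mu)$ or $Sp(V_\mu)$ according to the symmetry of the pairing.

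To state the decomposition rule, consider finite sums $\xi=\sum\xi_\lambda(q)[L(\lambda)]$ with coefficients in $\mathbb Z[q^{\pm1}]$. Call $\xi$ *reduced* if each $\xi_\lambda$ is invariant under $q\mapsto q^{-1}$ and involves only powers $q^j$ with $|j|$ less than the atypicality of $\lambda$. Define a $\mathbb Z[q^{\pm1}]$-linear map by
$$\mathrm{ds}\,[L(\lambda)]=\sum_{\nu\subset_1\lambda}(-q)^{\lambda/\nu}[L(\nu)].$$
We show that $\mathrm{ds}$ is injective on reduced elements. We also show that, for $\nu$ of atypicality $r>0$, there is a unique $\pi_\nu\in\ker\mathrm{ds}$ such that $\pi_\nu-(q^r+q^{-r})[L(\nu)]$ is reduced. For typical $\nu$ put $\pi_\nu=[L(\nu)]$.

**Theorem D (decomposition).** Let $M=L(\lambda^1)\otimes\dots\otimes L(\lambda^s)$. Then
$$(M:X(k,Y,\nu))=\sum_{\nu^1\subset_k\lambda^1,\dots,\nu^s\subset_k\lambda^s}\big(V_{\lambda^1/\nu^1}\otimes\dots\otimes V_{\lambda^s/\nu^s}:Y\big)\;p_\nu(\nu^1,\dots,\nu^s).\tag{1}$$
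The integers $p_\nu$, and auxiliary elements $c(\lambda^1,\dots,\lambda^s)$, are determined by the following recursion on $n$. Let $\xi$ be the unique reduced solution of
$$\mathrm{ds}\,\xi=\sum_{\nu^1\subset_1\lambda^1,\dots,\nu^s\subset_1\lambda^s}(-q)^{\sum_i\lambda^i/\nu^i}\,c(\nu^1,\dots,\nu^s),\tag{2}$$
with $\xi=0$ if $n=0$. Then
$$[M]-\xi|_{q=1}=\sum_\nu p_\nu(\lambda^1,\dots,\lambda^s)[P(\nu)],\qquad c(\lambda^1,\dots,\lambda^s)=\xi+\sum_\nu p_\nu(\lambda^1,\dots,\lambda^s)\,\pi_\nu.\tag{3}$$

By Theorem C, the first factor in (1) is a tensor product multiplicity for classical groups. The classes $[M]$ and $[P(\nu)]$ are given by the known character formulas [Bru]. The elements $\xi$ and $\pi_\nu$ are supported on the composition factors of $M$ and $P(\nu)$ respectively, so each step is a finite system of linear equations. The rule is recursive and is not manifestly positive.

**Sources of ideas.** Theorem B is modelled on Broué's parametrization of $p$-permutation modules [Bro]. Reduction to typical weights by translation functors is used for $DS$ in [GH]. Section 6 builds on [SV, BBM] and on the idea of super duality [CL].

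## 2. Facts used

Let $\Omega\in\mathfrak g\otimes\mathfrak g$ be the Casimir tensor of the supertrace form. The translation functor $F_i$ is the generalized $i$-eigenspace of $\Omega$ on $V\otimes-$. Its adjoint $E_i$ is a summand of $V^*\otimes-$.

**(F1)** [BS, §2; GS]. On a block, each of the following moves is realized by an $E_i$ or $F_i$ that depends only on the move.

* A *swap* exchanges a core symbol with an adjacent non-core label. It is an equivalence of blocks.
* A *cap* at non-core positions $i,i+1$ replaces the labels $\vee\wedge$ of a simple module by $\circ\times$. It kills simple modules with any other labels there.

**(F2)** (Serganova; see [GS, §5] and [HW1, §16]). Consider a block of atypicality $k$, and regard its core as a typical weight $\gamma$ of $C_k$. Call a module in the block *stable* if all $\vee$'s of its composition factors lie to the left of the core. Any finite set of modules becomes stable after suitable swaps.

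Let $M_\gamma$ be the $\gamma$-weight space for the torus of $C_k$. On stable modules, $M\mapsto M_\gamma$ is a fully faithful functor to the principal block of $K_k$, and it sends $L(\lambda)$ to $L(\lambda/\gamma)$. Any given module in that principal block lies in the image once $\gamma$ is far enough to the right. The positive root vectors outside $\operatorname{Lie}K_k$ kill $M_\gamma$.

**(F3)** [BS, MS]. If $\operatorname{Ext}^1(L(\lambda),L(\mu))\neq0$, then one of $\lambda,\mu$ arises from the other by exchanging the labels at the ends of one of its cups. The module $P(\nu)$ is injective, has socle $L(\nu)$, and has Loewy length $2r+1$, where $r$ is the atypicality. The classes $[P(\nu)]$ are linearly independent.

**(F4)** [DS, Se]. For odd $x$ with $[x,x]=0$, the functor $DS_xM=\ker x/\operatorname{im}x$ is monoidal, preserves cores, and commutes with translation functors. If $x,y$ are the two odd root vectors of $\operatorname{Lie}K_1$, then $M$ is projective if and only if $DS_xM=DS_yM=0$.

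**(F5)** [HW1, §16; HW2, Theorem 1.1]. For a maximally atypical weight $\lambda$ of $GL(k|k)$, $|\operatorname{sdim}L(\lambda)|$ is the number $e(\lambda)$ of orderings of its cups in which each cup precedes those inside it. The parity shifts of these modules that have positive superdimension generate, modulo negligible morphisms, the Tannakian category $\operatorname{Rep}H_k$.

## 3. Brauer functors

**Lemma 3.1.** The functor $\mathrm{Br}_k$ is symmetric monoidal. Each $\mathrm{Br}_Y$ commutes with translation functors, takes the Casimir operator to the Casimir operator, and preserves cores. In particular $\mathrm{Br}_k$ kills blocks of atypicality less than $k$.

*Proof.* The functor is restriction to $K_k$ followed by semisimplification, with the commuting action of $C_k$ retained. So it is symmetric monoidal.

The standard module of $K_k$ is negligible, so $\mathrm{Br}_kV=\mathbf 1\boxtimes V'$, where $V'$ is the standard module of $C_k$. The component of $\Omega$ from $V'\otimes M$ to itself is the Casimir tensor of $C_k$. This proves the claim on translation functors. It also proves the claim on the Casimir operator, which is the partial supertrace of $\Omega^2$ over $V$.

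Finally, $\mathrm{Br}_YM$ is the image of the map from $K_k$-invariants to $K_k$-coinvariants of $Y^*\otimes M$. Take a square-zero odd $x\in\operatorname{Lie}K_k$ of rank $k$. The map factors $C_k$-equivariantly through $DS_x(Y^*)\otimes DS_xM$. Now apply (F4). ∎

**Lemma 3.2.** On a block of atypicality $k$ with core $\gamma$, the functor $\mathrm{Br}_k$ is full, and $\mathrm{Br}_kL(\lambda)=L(\lambda/\gamma)\boxtimes L(\gamma)$.

*Proof.* Swaps are equivalences, commute with $\mathrm{Br}_k$, and do not change $\lambda/\gamma$. So we may assume that the modules involved are stable.

By Lemma 3.1, $\mathrm{Br}_YM$ is a direct sum of copies of the typical module $L(\gamma)$. Its multiplicity space is its $\gamma$-weight space. Hence, naturally in $M$,
$$\mathrm{Br}_kM\cong\overline{M_\gamma}\boxtimes L(\gamma),\tag{4}$$
where the bar denotes semisimplification. Semisimplification is full, so (F2) gives the result. ∎

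**Proof of Theorem A.** Fix a weight $\nu$ of $C_k$ with the core of $\lambda$. Take an innermost cup of $\nu$. Use swaps to move its left end past the core symbols under it, and then apply a cap. Repeat until no cups remain. The composite $\Theta_\nu$ sends $L(\nu)$ to a typical simple module $L(\gamma)$.

Apply the same moves to a simple module $L(\mu)$ with this core, for $G$ or for $C_k$. At each stage the result is zero unless the chosen cup is also a cup of the current diagram. If it is, that cup is deleted and the others are kept. All moves take place under the cups of $\nu$, so $\varphi_\gamma=\varphi_\nu$. Thus
$$\Theta_\nu L(\mu)=\begin{cases}L(\mu')\text{ with }\mu'/\gamma=\mu/\nu,&\text{if }\nu\subset\mu,\\0,&\text{otherwise.}\end{cases}\tag{5}$$
For $C_k$-modules $Q$ in the block of $\nu$, this gives $[Q:L(\nu)]=[\Theta_\nu Q:L(\gamma)]$. Therefore
$$[\mathrm{Br}_YL(\lambda):L(\nu)]=[\mathrm{Br}_Y\Theta_\nu L(\lambda):L(\gamma)].$$
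By (5) and Lemma 3.2, this number is $1$ if $\nu\subset_k\lambda$ and $Y=L(\lambda/\nu)$, and is $0$ otherwise.

Suppose $\nu,\nu'\subset_k\lambda$. The right end of a cup of $\nu$ is labelled $\wedge$ in $\lambda$, and hence in $\nu'$. The same holds with $\nu,\nu'$ exchanged. By (F3) there are no extensions between the composition factors, so $\mathrm{Br}_YL(\lambda)$ is semisimple. ∎

It follows by monoidality that, for $M\in\mathcal T$, each $\mathrm{Br}_YM$ lies in $\mathcal T_{m-k|n-k}$ and vanishes unless $Y\in\mathcal Y_k$.

**Lemma 3.3.** Let $n\ge1$ and $M\in\mathcal T$. Then $M|_{K_1}$ is, up to parity shifts, a sum of Berezinian powers and a projective module. If $\mathrm{Br}_1M=0$, then $M$ is projective.

*Proof.* Let $x,y$ be as in (F4). The preceding count of composition factors, with $k=1$, applies equally to $DS_x$ and $DS_y$. Indeed, these functors preserve cores, commute with translation functors and with taking $\gamma$-weight spaces, and send $\mathrm{Ber}^a$ to a line.

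So for simple $L$, both $DS_xL$ and $DS_yL$ have the dimension of $\bigoplus_a\mathrm{Br}_{\mathrm{Ber}^a}L$. Both functors therefore kill a complement to the Berezinian summands of $L|_{K_1}$. That complement is projective by (F4).

The first assertion passes to tensor products and summands. The second follows from the first and (F4). ∎

**Lemma 3.4 (transitivity).** For $M\in\mathcal T$,
$$\mathrm{Br}_j\mathrm{Br}_iM\cong\Gamma(M):=\bigoplus_{Y\in\mathcal Y_{i+j}}\operatorname{Res}_{i,j}Y\boxtimes\mathrm{Br}_YM.$$

*Proof.* Put $l=i+j$ and $\operatorname{Res}=\operatorname{Res}_{i,j}$.

*Step 1: $\operatorname{Res}$ kills the negligible objects of $\mathcal T_{l|l}$.* It kills the simple modules that are not maximally atypical, by Theorem A. For maximally atypical $\lambda$ we have
$$\operatorname{sdim}L(\lambda)=\sum_{\nu\subset_i\lambda}\operatorname{sdim}L(\lambda/\nu)\operatorname{sdim}L(\nu),\qquad e(\lambda)=\sum_{\nu\subset_i\lambda}e(\lambda/\nu)e(\nu).$$
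The second identity comes from cutting an ordering after its first $i$ cups. By (F5), all terms of the first sum have the same sign. So, after normalizing parities, $\operatorname{Res}$ sends tensor products of simple modules into $\operatorname{Rep}(H_i\times H_j)$. In that category an object of dimension zero is zero.

*Step 2: tensor products of simple modules.* Fix $\nu'\subset\lambda$. The map $\nu\mapsto\nu/\nu'$ identifies the weights between $\nu'$ and $\lambda$ with the weights contained in $\lambda/\nu'$. The formula for $\varphi$ gives
$$(\lambda/\nu')/(\nu/\nu')=\lambda/\nu.\tag{6}$$
So Theorem A proves the lemma for simple $M$. Both sides are multiplicative in $M$, the right side by Step 1.

*Step 3: summands.* The algebra $R$ of all $K_l$-endomorphisms of $M$ acts on $\mathrm{Br}_j\mathrm{Br}_iM$, and the action of $C_l$ factors through $R$. The simple $R$-modules are the multiplicity spaces of the indecomposable $K_l$-summands $Y$ of $M$. Applying a primitive idempotent shows that the one belonging to $Y$ occurs with multiplicity $\operatorname{Res}Y$.

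Hence $\mathrm{Br}_j\mathrm{Br}_iM$ has a filtration by $C_l$-submodules whose associated graded object is $\Gamma(M)$ plus terms coming from negligible $Y$. For a tensor product of simple modules the extra terms vanish, by Step 2 and a dimension count. They therefore vanish for each of its summands $M$.

It follows that $\dim\operatorname{Hom}(T,\mathrm{Br}_j\mathrm{Br}_iM)\le\dim\operatorname{Hom}(T,\Gamma(M))$ for all $T$. Equality holds for the whole tensor product, so it holds for each summand. By Auslander's criterion [Bo], modules with the same function $T\mapsto\dim\operatorname{Hom}(T,-)$ are isomorphic. ∎

## 4. Proof of Theorem B

In this section $T$ denotes a tensor product of copies of the standard module and its dual.

**Lemma 4.1.** Let $Z$ lie in a block of atypicality $k$, and let $X$ be a summand of $T\otimes Z$. Then $\mathrm{Br}_k$ is surjective on $\operatorname{Hom}(X,M)$ and on $\operatorname{Hom}(M,X)$, for every $M$.

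*Proof.* We may take $X=T\otimes Z$. By adjunction and monoidality, we may then take $X=Z$. Since $\mathrm{Br}_k$ preserves cores, only the component of $M$ in the block of $Z$ matters. Lemma 3.2 applies. ∎

**Lemma 4.2.** If $Q\neq0$ is projective, then every $P(\nu)$ is a summand of some $T\otimes Q$.

*Proof.* The standard module is faithful, so every simple module is a composition factor of some $T^*$. Hence $\operatorname{Hom}(T\otimes Q,L(\nu))=\operatorname{Hom}(Q\otimes L(\nu)^*,T^*)$ is nonzero for some $T$. ∎

**Construction.** Fix $(k,Y,\nu)$. Since $\operatorname{sdim}Y\neq0$, the module $Y$ lies in the principal block. By (F2) and (4), some $Z$ in a block of atypicality $k$ has $\mathrm{Br}_kZ=Y\boxtimes L(\gamma)$.

By Lemma 4.2, $Y\boxtimes P(\nu)$ is a summand of $\mathrm{Br}_k(T\otimes Z)$ for some $T$. By Lemma 4.1, its idempotent lifts to a primitive idempotent of $\operatorname{End}(T\otimes Z)$. Let $X=X(k,Y,\nu)$ be the image of the lift. Then $X$ is indecomposable, $\mathrm{Br}_kX=Y\boxtimes P(\nu)$, and $\mathrm{Br}_iX=0$ for $i>k$. In particular $X$ determines its triple.

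**Properties 1 and 2.** The multiplicity $(M:X)$ is the rank of the composition pairing
$$\operatorname{Hom}(M,X)\times\operatorname{Hom}(X,M)\to\operatorname{End}(X)/\mathrm{rad}=\mathbb C.$$
By Lemma 4.1, this is the pullback along surjections of the same pairing for $\mathrm{Br}_kM$ and $\mathrm{Br}_kX$. The two ranks agree. This proves property 2, and uniqueness in property 1 follows.

**The module $X$ lies in $\mathcal T$.** Write $Y$ as a summand of $\bigotimes L(\mu^i)$, with each $\mu^i$ maximally atypical. Choose $\lambda^i$ of atypicality $k$, with core $\gamma$ and $\lambda^i/\gamma=\mu^i$. Then $\mathrm{Br}_Y(\bigotimes L(\lambda^i))$ is nonzero and projective. By Lemma 4.2 and property 2, $X$ is a summand of some $T\otimes\bigotimes L(\lambda^i)$.

**Exhaustion.** Let $M\in\mathcal T$ be indecomposable. Take $k$ maximal with $\mathrm{Br}_kM\ne0$, and choose $Y\in\mathcal Y_k$ with $\mathrm{Br}_YM\neq0$.

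This module is projective. If $k=n$, this holds because $C_n$ is reductive. If $k<n$, Lemma 3.4 gives $\mathrm{Br}_1\mathrm{Br}_YM=0$, and Lemma 3.3 applies. By property 2, some $X(k,Y,\nu)$ is a summand of $M$, and so equals $M$.

**Property 3.** Apply property 2 to $M=X(k,Y,\nu)$. It shows that $Y\boxtimes P(\nu)$ is the only summand with projective second factor in any $\mathrm{Br}_lM$.

By Lemma 3.4, $\mathrm{Br}_j\mathrm{Br}_iM$ therefore has summands with projective last factor only when $i+j=k$. In that case they are the $Y'_a\boxtimes Y''_a\boxtimes P(\nu)$. Exhaustion and property 2 for the group $C_i$ now give the decomposition of $\mathrm{Br}_iM$. ∎

Theorem A, monoidality and property 2 also prove formula (1), with
$$p_\nu(\nu^1,\dots,\nu^s)=\big(L(\nu^1)\otimes\dots\otimes L(\nu^s):P(\nu)\big).\tag{7}$$

## 5. Proof of Theorem C

By [HW2, Theorem 1.5], the conjecture is equivalent to the statement that every $I\in\mathcal Y_k$ with $\operatorname{sdim}I=\pm1$ is a Berezinian power. This is clear for $k=1$. We argue by induction, with $G=GL(k|k)$.

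The object $\operatorname{Res}_{1,k-1}I$ is a one-dimensional representation of $H_1\times H_{k-1}$. By induction it equals $\mathrm{Ber}^a\boxtimes\mathrm{Ber}^b$ for some $a,b$. Since $I=X(k,I,\varnothing)$, Theorem B(3) gives
$$\mathrm{Br}_1I\cong\mathrm{Ber}^a\boxtimes\mathrm{Ber}^b,$$
with no further summands of superdimension zero.

Write $I\otimes I^*=\mathbf 1\oplus Q$. Then $\mathrm{Br}_1Q=0$, so $Q$ is projective by Lemma 3.3. Thus $I$ is endotrivial.

Talian [T] proved that every endotrivial $\mathfrak{gl}(m|n)$-module is, up to projective summands, the $j$-th syzygy of a one-dimensional module for some $j\in\mathbb Z$. The non-projective part of its restriction to $K_1$ then has dimension $2|j|+1$. For $I$ this dimension is $1$, by Lemma 3.3. So $j=0$, and $I$ is one-dimensional. ∎

## 6. Hodge theory of the Casimir operator

It remains to compute the numbers (7). This section proves what we need about the Jordan forms of Casimir operators.

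For a nilpotent operator $N$ on $B$, let $\mathrm{gr}^N_jB$ be the graded pieces of its monodromy filtration, centred at $0$. Put
$$\chi(B;N)=\sum_jq^j\dim\mathrm{gr}_j^NB.$$
A Jordan block of size $l+1$ contributes $q^l+q^{l-2}+\dots+q^{-l}$. The filtration makes sense in any abelian category and is preserved by exact functors.

A complex local system is *of Hodge type* if it is a direct summand of the complexification of a sum of polarizable integral variations of Hodge structure. This class is closed under sums, summands, pullbacks, and twists by characters of finite order. We use three theorems about such local systems.

* **(H1)** On a smooth algebraic variety, they are semisimple [De, 4.2.6].
* **(H2)** Take nearby cycles along a smooth boundary divisor $u=0$. The associated graded local system for the monodromy filtration is of Hodge type on that divisor [Sch; Sai, §5].
* **(H3)** Let $N,N'$ be the logarithms of the unipotent parts of the two monodromies on $(\Delta^*)^2$. The monodromy filtration of $N+N'$ induces on $\mathrm{gr}^N_j$ the monodromy filtration of $N'$, centred at $j$ [CK, Theorem 3.3].

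A *KZ module* is a finite-dimensional space $B$ with operators $\Omega_{ij}=\Omega_{ji}$ such that
$$\nabla_\kappa=d-\kappa^{-1}\sum_{i<j}\Omega_{ij}\,d\log(z_i-z_j)$$
is a flat connection on configuration space. Call $B$ *Hodge* if this local system is of Hodge type for all large integers $\kappa$.

For a set $S$ of indices, let $N_S$ be the nilpotent part of $\Omega_S=\sum_{i<j\in S}\Omega_{ij}$. It commutes with the *inner* operators $\Omega_{ij}$, for $i,j\in S$. It also commutes with the *fused* operators $\sum_{i\in S}\Omega_{ij}$ and $\Omega_{jl}$, for $j,l\notin S$.

**Lemma 6.1.** Let $B$ be Hodge.

(a) $B$ is semisimple over the algebra $\mathcal A$ generated by the $\Omega_{ij}$.

(b) $\mathrm{gr}^{N_S}B$ is Hodge both for the inner operators and for the fused operators.

(c) Let $S\subset S'$, and let $N,N'$ be $N_S,N_{S'}$ in either order. For every direct summand $Z$ of the $\mathbb C[N,N']$-module $B$,
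$$\chi(Z;N+N')=\sum_jq^j\chi(\mathrm{gr}_j^NZ;N').$$

*Proof.* (a) The monodromy operators lie in $\mathcal A$. For the monodromy $T_{ij}$ around $z_i=z_j$, we have $\kappa(T_{ij}-1)/2\pi\sqrt{-1}\to\Omega_{ij}$ as $\kappa\to\infty$. Generating $\mathcal A$ is an open condition, so the $T_{ij}$ generate $\mathcal A$ for large $\kappa$. Apply (H1).

(b) Substitute $z_i=z_*+uw_i$ for $i\in S$. The connection has a logarithmic pole along $u=0$, given by $\Omega_S/\kappa$. At $u=0$, its remaining terms are the inner connection in the $w_i$ and the fused connection in the other variables. For large $\kappa$, no two eigenvalues of the residue differ by a nonzero integer. So these terms describe the nearby cycles, and the monodromy around $u=0$ is $\exp(2\pi\sqrt{-1}\,\Omega_S/\kappa)$. Apply (H2) and restrict to either factor.

(c) Fix distinct nonzero numbers $w_i$. Put $z_i=uu'w_i$ on $S$, $z_i=u'w_i$ on $S'\setminus S$, and $z_i=w_i$ elsewhere. As in (b), the two local monodromies are simultaneously conjugate to the exponentials of $2\pi\sqrt{-1}\,\Omega_S/\kappa$ and $2\pi\sqrt{-1}\,\Omega_{S'}/\kappa$. Apply (H3), whose conclusion passes to direct summands. ∎

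**Proposition 6.2.** Let $L_1,\dots,L_s$ be simple highest weight $\mathfrak{gl}(d)$-modules, possibly infinite-dimensional, with rational highest weights $\lambda_i$. Put $M=\bigotimes L_i$ and $S=\{1,\dots,s\}$. Then $\mathrm{gr}^{N_S}M_\beta$ is Hodge for every weight $\beta$.

*Proof.* Passing to $\mathfrak{sl}(d)$ changes the $\Omega_{ij}$ by rational scalars, which is harmless.

Add a simple module $L_0$ of highest weight $\lambda_0=\tau\rho$. Here $\tau$ is a large rational number whose denominator is a large prime. Then no weight of $L_0\otimes M$ pairs integrally with a root. So $L_0\otimes M$ is a direct sum of simple Verma modules.

Let $B$ be its space of singular vectors of weight $\lambda_0+\beta$. By semisimplicity, the tensor Shapovalov form is nondegenerate on $B$. Let $v_i$ be the highest weight vector of $L_i$. Taking the coefficient of $v_0$ gives a map $B\to M_\beta$, which is injective because $L_0$ is simple. It commutes with $\Omega_{ij}$ for $i,j\in S$. We show that this map is bijective and that $B$ is Hodge. Lemma 6.1(b) then finishes the proof.

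Write $\sum_{i\in S}\lambda_i-\beta=\alpha_1+\dots+\alpha_p$ as a sum of simple roots, with repetitions allowed. Put
$$\Phi=\prod_{i<l}(z_i-z_l)^{(\lambda_i,\lambda_l)}\prod_{i,j}(t_j-z_i)^{-(\alpha_j,\lambda_i)}\prod_{j<l}(t_j-t_l)^{(\alpha_j,\alpha_l)}.$$
Let $U\subset\mathbb C^p$ be the complement of all hyperplanes $t_j=z_i$ and $t_j=t_l$. Let $A^\bullet$ be the algebra generated by their logarithmic forms. Set
$$\eta=d_t\log\Phi,\qquad \mathcal V=(A^p/\eta A^{p-1})^*.$$

The space $A^p$ has a basis $\omega_J$, indexed by the distributions $J=(J_0,\dots,J_s)$ of $1,\dots,p$ into ordered lists. The form $\omega_J$ is $dt_1\cdots dt_p$ multiplied, for each nonempty list $J_i=(j_1,\dots,j_b)$, by
$$\frac1{(t_{j_1}-t_{j_2})\cdots(t_{j_{b-1}}-t_{j_b})(t_{j_b}-z_i)}.$$
Let $f_{J_i}$ be the corresponding product of negative Chevalley generators. The element $\sum_J\omega_J\otimes f_{J_0}v_0\otimes\dots\otimes f_{J_s}v_s$ defines a map $\psi:(A^p)^*\to L_0\otimes M$. For large $\kappa$, the following facts are known.

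1. Integration of the forms $\Phi^{1/\kappa}\omega_J$ identifies the twisted homology $H_p(U,\mathcal L)\cong H^p_c(U,\mathcal L)$ with $\mathcal V$ [ESV]. Here $\mathcal L$ is the rank one local system defined by $\Phi^{1/\kappa}$. The map $\psi$ sends $\mathcal V$ into $B$ and intertwines the Gauss–Manin and KZ connections [SV, Theorem 7.2.5].
2. Let $\Sigma$ be the group of permutations of the $t_j$ that preserve the assignment $j\mapsto\alpha_j$. The map $\psi$ factors through the projection onto the sign-isotypic part for $\Sigma$. On that part, the contravariant form $\mathsf S$ of the weighted arrangement is a nonzero multiple of the pullback of the Shapovalov form [SV, Theorem 6.6; V, §5].
3. The natural map $H_c^p(U,\mathcal L)\to H^p(U,\mathcal L)$ is a nonzero multiple of $\mathsf S:\mathcal V\to\mathcal V^*$ [BBM, §1.1].

Let $A'\subset A^p$ be the span of the $\omega_J$ with $J_0=\varnothing$. We claim that, for large $\tau$,
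$$A'\longrightarrow A^p/\eta A^{p-1}\quad\text{is bijective.}\tag{8}$$

Put $\eta_0=\sum_jd\log(t_j-z_0)$, so that $\eta/\tau\to-\eta_0$ as $\tau\to\infty$. If $J_0\ne\varnothing$, write $\omega_J=\omega'\omega''$. Here $\omega'$ is a top form of the central arrangement in the variables of $J_0$, and $\omega''$ is a top form in the other variables.

Let $\eta'=\sum_{j\in J_0}d\log(t_j-z_0)$. Let $\partial$ be the odd derivation that sends each logarithmic generator of the central arrangement to $1$. Applying $\partial$ to $\eta'\omega'=0$ gives $|J_0|\,\omega'=\eta'\,\partial\omega'$. Since $(\eta_0-\eta')\omega''=0$, we obtain
$$|J_0|\,\omega_J=\eta_0\,(\partial\omega')\,\omega''.$$
Thus $A^p=A'+\eta_0A^{p-1}$, and the map (8) is surjective for large $\tau$.

For generic exponents, $A^p/\eta A^{p-1}$ has dimension equal to the absolute value of the Euler characteristic of $U$ [V, §2.2]. This number is $s(s+1)\cdots(s+p-1)=\dim A'$. The dimension can only increase under specialization, so (8) follows.

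The $v_0$-coefficient of $\psi$ is restriction to $A'$ followed by a surjection $(A')^*\to M_\beta$. By (8), it maps $\mathcal V$ onto $M_\beta$. Hence $\psi(\mathcal V)=B$ and $B\cong M_\beta$.

The Shapovalov form is nondegenerate on $B$, so facts 1–3 identify the local system $B$ with the sign-isotypic part of
$$\operatorname{im}\big(H^p_c(U,\mathcal L)\to H^p(U,\mathcal L)\big).$$
The exponents are rational. So this is a direct summand of $\operatorname{im}(H_c^p\to H^p)$ for a family of finite cyclic covers of $U$, which is a pure polarizable variation of Hodge structure. ∎

**Proposition 6.3.** Let $L_1,\dots,L_t$ be simple $G$-modules. Let $L_0$ be the simple $\mathfrak{gl}(m|n)$-module of highest weight $(\frac12,\dots,\frac12\,|\,0,\dots,0)$. Then $L_0\otimes L_1\otimes\dots\otimes L_t$ is Hodge.

*Proof.* Put $D=\mathbb C^m$. Let $W$ be a super vector space, $A$ a finite-dimensional simple $\mathfrak{gl}(D)$-module with rational highest weight, and $\sigma$ a partition. Consider the parabolic Verma module
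$$\operatorname{Sym}(D^*\otimes W)\otimes A\otimes S_\sigma W$$
of $\mathfrak{gl}(D\oplus W)$. Let $L(W)$ be its simple quotient, or zero if $S_\sigma W=0$. The degree $b$ part of $L(W)$ is the image of the map
$$\operatorname{Sym}^b(D^*\otimes W)\otimes A\otimes S_\sigma W\longrightarrow(D^*\otimes W)^{\otimes b}\otimes A\otimes S_\sigma W$$
given by applying $b$ elements of $\operatorname{Hom}(W,D)$.

This map is computed by commuting elements $x\in\operatorname{Hom}(W,D)$ past elements $y\in\operatorname{Hom}(D,W)$. The commutator has a term $xy\in\mathfrak{gl}(D)$ and a term $yx\in\mathfrak{gl}(W)$. In both, $x$ is contracted with one existing tensor factor $W$, and no trace over $W$ occurs. So the map is a combination of permutations of the factors $W$, with coefficients that are linear maps independent of $W$.

The same holds for the operators $\Omega_{ij}$ on a tensor product $\bigotimes L_i(W)$. In particular, their $\mathfrak{gl}(W)$-parts are sums of transpositions. The part of degree $e$ in $W$ therefore has the form
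$$(W^{\otimes e}\otimes B_e)_{\mathfrak S_e},$$
where $B_e$ is a KZ module independent of $W$, with a commuting action of $\mathfrak S_e$.

For $W=\mathbb C^e$, the space $B_e$ is a finite sum of $\mathfrak{gl}(m+e)$-weight spaces. By Proposition 6.2, $\mathrm{gr}^{N_S}B_e$ is Hodge, where $S$ is the full index set. Now take $W=\mathbb C^{0|n}$. It follows that $\mathrm{gr}^{N_S}\bigotimes L_i(\mathbb C^{0|n})$ is Hodge, being a summand of a finite sum of such modules.

Each of the given modules $L_0,\dots,L_t$ has the form $L(\mathbb C^{0|n})$, up to parity and a Berezinian twist. Twists change the $\Omega_{ij}$ by rational scalars. Finally, all composition factors of $L_0\otimes\dots\otimes L_t$ are typical, because of the half-integer shift. So this module is semisimple [K], and $N_S=0$. ∎

## 7. Proof of Theorem D

Let $N_M$ be the nilpotent part of the Casimir operator on a $G$-module $M$. Define its *$q$-character* by
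$$\operatorname{ch}_qM=\sum_jq^j\,[\mathrm{gr}^{N_M}_jM].$$
It is additive on direct sums, invariant under $q\mapsto q^{-1}$, and equal to $[M]$ at $q=1$.

**Lemma 7.1.** If $M$ has no projective summand, then $\operatorname{ch}_qM$ is reduced. If $\nu$ has atypicality $r>0$, then $\operatorname{ch}_qP(\nu)-\epsilon(q^r+q^{-r})[L(\nu)]$ is reduced for some $\epsilon\in\{0,1\}$.

*Proof.* Let $P=P(\nu)$ have atypicality $r$. Simple modules have no self-extensions, so $N_PP\subset\operatorname{rad}^2P$. By (F3), $N_P^rP\subset\operatorname{soc}P=L(\nu)$. This gives the second claim.

If $M$ has no projective summand, then every map $P\to M$ kills $\operatorname{soc}P$, because $P$ is injective. So $N_M^r=0$ on each block component of $M$ of atypicality $r$. ∎

**Lemma 7.2.** A reduced element $\xi$ with $\mathrm{ds}\,\xi=0$ is zero.

*Proof.* Work in one block, of atypicality $r\ge1$. By (6) we may delete the core, and regard weights as $r$-element subsets of $\mathbb Z$. Write $|\mu|$ for the sum of the elements of $\mu$.

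Put $\Delta_\mu=\sum q^{j}[L(\lambda)]$. The sum is over those $\lambda$ for which $\mu$ contains exactly one end of each cup, and $j$ counts the right ends in $\mu$. The sum is finite and has the following properties.

* It contains $[L(\mu)]$ with coefficient $1$. All other terms have $|\lambda|<|\mu|$.
* It has exactly one term $q^r[L(\mu^-)]$ of degree $r$, and $\mu\mapsto\mu^-$ is injective. This holds because a cup diagram is determined by its right ends, which can be prescribed arbitrarily.
* $\mathrm{ds}\,\Delta_\mu=0$. Indeed, a weight $\nu$ can contribute only if $\mu$ contains one end of each cup of $\nu$ and one free position $p$ of $\nu$. Let $b=\varphi_\nu(p)$. The added cup either starts or ends at $p$. So the coefficient of $[L(\nu)]$ is a power of $q$ times $(-q)^b+q(-q)^{b-1}=0$.

Choose $R$ so that all weights occurring in $\xi$ lie in $(R,\infty)$. Subtract multiples of the $\Delta_\mu$ with $\mu\subset(R,\infty)$, in decreasing order of $|\mu|$. After finitely many steps we obtain $\xi'\in\ker\mathrm{ds}$, none of whose weights lies in $(R,\infty)$.

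Every cup of every weight occurring in $\xi'$ has right end greater than $R$. Call such a cup *crossing* if its left end is at most $R$. Each weight occurring in $\xi'$ has a crossing cup.

Suppose $\xi'\ne0$. Choose $\lambda$ in its support with the fewest crossing cups, and remove its outermost crossing cup to get $\nu$. By minimality, any $\lambda'\supset_1\nu$ in the support is obtained by adding a crossing cup to $\nu$. An added cup joins consecutive free positions of $\nu$, so there is only one choice, and $\lambda'=\lambda$. Then $[L(\nu)]$ has a nonzero coefficient in $\mathrm{ds}\,\xi'$, a contradiction.

Thus $\xi=\sum a_\mu(q)\Delta_\mu$, a finite sum. Suppose $\xi\ne0$, and let $h$ be the largest exponent of $q$ in any $a_\mu$. If $|\mu|$ is maximal among the nonzero terms, then $a_\mu=\xi_\mu$ is invariant under $q\mapsto q^{-1}$. So $h\ge0$. By the second property, the coefficient of $q^{h+r}$ in $\xi$ is nonzero. This contradicts reducedness. ∎

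**Proposition 7.3.** For $n\ge1$ and $M\in\mathcal T$,
$$\mathrm{ds}(\operatorname{ch}_qM)=\sum_{a\in\mathbb Z}(-q)^a\operatorname{ch}_q\mathrm{Br}_{\mathrm{Ber}^a}M.\tag{9}$$

*Proof.* We may assume that $M$ is an indecomposable summand of a product $L_1\otimes\dots\otimes L_s$ of simple modules. Fix a weight $\nu$ of $C_1$ with the core of $M$. We compare the coefficients of $[L(\nu)]$.

*Step 1: reduction to $GL(1|1)$.* Let $\Theta$ be $\Theta_\nu$ followed by swaps that make $\Theta M$ stable. Let $\gamma$ be the resulting core. Then $\Theta$ is a summand of the functor $-\otimes L_{s+1}\otimes\dots\otimes L_t$, where each new factor is $V$ or $V^*$. It sends each simple module in the block of $M$ to a simple module or to zero.

Put $Z=(\Theta M)_\gamma$. It lies in the principal block of $K_1$. So it is a graded module $\bigoplus Z_a$ over the exterior algebra on the odd root vectors $x,y$, which have degrees $1,-1$. Here $Z_a$ has the weight of $\mathrm{Ber}^a$. By Lemma 3.3, $Z$ is the sum of a trivial module and a free module over this algebra.

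Two commuting nilpotent operators act on $Z$, namely $N=\Theta(N_M)$ and $N'=N_{\Theta M}$. By the last sentence of (F2), $N'$ is the nilpotent part of the Casimir operator of $K_1$. That is, $N'=2yx$.

Let $\lambda_a\supset_1\nu$ be the weight with $\lambda_a/\nu=a$. Let $\xi_a$ be the coefficient of $[L(\lambda_a)]$ in $\operatorname{ch}_qM$. Let $\zeta_a$ be the coefficient of $[L(\nu)]$ in $\operatorname{ch}_q\mathrm{Br}_{\mathrm{Ber}^a}M$. Exactness of $\Theta$, formula (5) and Lemma 3.1 give
$$\xi_a=\chi(Z_a;N),\qquad\zeta_a=\chi(\bar Z_a;N),\qquad\text{where }\bar Z=(\ker x\cap\ker y)/xyZ.$$
We must show that $\sum(-q)^a\xi_a=\sum(-q)^a\zeta_a$.

*Step 2: $N'$ acts by zero on $\mathrm{gr}^NZ$.* Apply Proposition 6.3 to $L_0\otimes\dots\otimes L_t$. Put $S=\{1,\dots,s\}$ and $S'=\{1,\dots,t\}$. Then $N$ and $N'$ are the restrictions of $2N_S$ and $2N_{S'}$.

Let $Q=\mathrm{gr}^{N_M}M$. By Lemma 6.1(a) and (b), the fused operators generate a semisimple algebra $\mathcal A$ of endomorphisms of
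$$L_0\otimes Q\otimes L_{s+1}\otimes\dots\otimes L_t.$$
The functor $\Theta$ is defined by generalized eigenspaces of sums of fused operators. So the projector onto $L_0\otimes\Theta Q$ belongs to $\mathcal A$. The operator $N'$ also belongs to $\mathcal A$, because $\Omega_S$ is scalar on $Q$. Let $z\in\mathcal A$ be the product of these two elements.

A composition series of $Q$ induces an $\mathcal A$-stable filtration of this space. The element $z$ kills its graded pieces, since $\Theta L$ is simple or zero for each composition factor $L$. So $z$ lies in a nilpotent ideal of $\mathcal A$, and $z=0$. This proves the claim.

Now apply Lemma 6.1(c) in both orders:
$$\xi_a=\chi(Z_a;N)=\chi(Z_a;N+N')=\sum_jq^j\chi(\mathrm{gr}_j^{N'}Z_a;N).\tag{10}$$

*Step 3: evaluation of (10).* Put $U=Z/\ker(xy)$ and $u_a=\chi(U_a;N)$. The graded pieces for $N'$ are
$$\mathrm{gr}_1=U,\qquad\mathrm{gr}_0=\ker(xy)/xyZ,\qquad\mathrm{gr}_{-1}=xyZ\cong U.$$
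Consider the maps
$$U\oplus U\xrightarrow{(u,u')\mapsto xu+yu'}\mathrm{gr}_0\xrightarrow{v\mapsto(yv,\,xv)}xyZ\oplus xyZ.$$
They commute with $N$. Their composite is an isomorphism, and the second map has kernel $\bar Z$. Hence $(\mathrm{gr}_0)_a\cong\bar Z_a\oplus U_{a-1}\oplus U_{a+1}$ as $\mathbb C[N]$-modules. So (10) reads
$$\xi_a=\zeta_a+u_{a-1}+(q+q^{-1})u_a+u_{a+1}.$$
Multiply by $(-q)^a$ and sum over $a$. The terms involving the $u_a$ cancel. ∎

**Completion of the proof.** Let $\nu$ be atypical. Since $P(\nu)=X(0,\mathbf 1,\nu)$, it lies in $\mathcal T$ and is killed by $\mathrm{Br}_1$. So (9) gives $\mathrm{ds}(\operatorname{ch}_qP(\nu))=0$. By Lemma 7.2, the number $\epsilon$ in Lemma 7.1 must be $1$. Thus $\pi_\nu$ exists, is unique, and equals $\operatorname{ch}_qP(\nu)$.

We prove by induction on $n$ that the recursion produces $c(\lambda^1,\dots,\lambda^s)=\operatorname{ch}_qM$ and the multiplicities (7). For $n=0$ this is complete reducibility.

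For $n>0$, write $M=M'\oplus\bigoplus_\nu P(\nu)^{\oplus p_\nu}$, where $M'$ has no projective summand. The element $\xi=\operatorname{ch}_qM'$ is reduced, by Lemma 7.1. It solves (2), by (9), Theorem A and the induction hypothesis. It is the only reduced solution, by Lemma 7.2.

Additivity now gives (3), and the $p_\nu$ are determined because the classes $[P(\nu)]$ are linearly independent. Formula (1) was proved at the end of Section 4. ∎

The same argument determines the characters of the individual indecomposables.

**Corollary 7.4.** Let $k\ge1$ and $\operatorname{Res}_{1,k-1}Y=\bigoplus_i\mathrm{Ber}^{a_i}\boxtimes Y_i$. Then $\operatorname{ch}_qX(k,Y,\nu)$ is the unique reduced solution of
$$\mathrm{ds}\,\xi=\sum_i(-q)^{a_i}\operatorname{ch}_qX(k-1,Y_i,\nu).$$
The recursion starts from $\operatorname{ch}_qX(0,\mathbf 1,\nu)=\pi_\nu$.

*Proof.* Combine Theorem B(3), Proposition 7.3, and Lemmas 7.1 and 7.2. ∎

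**Example.** Denote a maximally atypical simple module of $GL(2|2)$ or $GL(1|1)$ by the set of its $\vee$'s. Then
$$\mathrm{ds}\{a,a+1\}=(-q)^{a+1}\{a+1\},\qquad \mathrm{ds}\{a,b\}=(-q)^{a+1}\{b\}+(-q)^{b-1}\{a\}\quad(b\ge a+2).$$
Take $L=\mathfrak{psl}(2|2)=\{-1,1\}$, of dimension $14$. For $L\otimes L$, equation (2) is $\mathrm{ds}\,\xi=\{2\}+2\{0\}+\{-2\}$. Its reduced solution is
$$\xi=(q+q^{-1})\{-1,1\}+\{-1,2\}+\{-2,1\}+\{0,1\}+\{-2,-1\}+2\{-1,0\}.$$
At $q=1$ this has dimension $28+34+34+1+1+2=100$. So $L\otimes L$ is the sum of the trivial module, an indecomposable module of dimension $99$, and a projective module of dimension $96$. The summand of dimension $99$ is the exterior square of $L$.
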